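\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\LL}{\mathbb L}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ba}{\mathbf a}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Siegel's Theorem for Fewnomials]{Siegel's Theorem for Fewnomials and Exponential Diophantine Equations with a Variable Base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(t,y)$ be an irreducible polynomial over a number field, with a bounded number of terms and bounded degree in $y$. If the curve $f=0$ has at least three places over $t=\infty$, we prove that its $S$-integral points satisfy $h(t)\le C(1+h(f))$, where $C$ does not depend on the degree in $t$. This follows from a Roth-type inequality with the same uniformity. We also obtain uniform versions of the theorems of Runge and Sprind\v zuk. We apply these results to perfect powers with few digits in a variable base, to families of unit equations, and to Hilbert's irreducibility theorem.
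\end{abstract}

\maketitle

\section{Introduction and Main Theorems}

\subsection{Introduction}
A fewnomial is a polynomial whose number of terms is bounded while its degree is arbitrary. Completing work of Schinzel \cite{Sch} and Zannier \cite{Zan} that began with a conjecture of Erd\H os and R\'enyi, Fuchs, Mantova and Zannier proved the following.

\begin{theorem}[{\cite[Theorem 1.1]{FMZ}}]\label{FMZthm}
Suppose that $f\in\mathbb C[t,y]$ is monic of degree $d\ge1$ in $y$ and involves at most $\ell$ powers of $t$. Then the number of terms of any root $y\in\mathbb C[t]$ of $f$ is bounded in terms of $\ell$ and $d$.
\end{theorem}

When an integer $\xi$ is substituted for $t$, the equation $f=0$ becomes an exponential Diophantine equation
\begin{equation}\label{expeq}
F(\xi^{m_1},\dots,\xi^{m_n},y)=0 .
\end{equation}
Most work on \eqref{expeq} fixes either the base or the exponents.

If the base is fixed, then the powers $\xi^{m_j}$ are $S$-units and the Subspace Theorem is available. Corvaja and Zannier \cite{CZ05} used it under a condition on the relative sizes of the exponents. In \cite{CZ13} they combined it with Pad\'e approximation to treat perfect powers with four binary digits; see \cite{DNR} for a recent extension. Wang and Xiao \cite[\S4]{WX} obtained degeneracy for $y^d=1+2^{m_1}+\dots+2^{m_n}$ from a GCD inequality, also under a condition on the exponents.

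If the exponents are fixed, then \eqref{expeq} is a curve, and one has Siegel's theorem. We recall the case that concerns us.

\begin{theorem}[Siegel--Mahler, see {\cite{CZ02}}]\label{Siegel}
Let $k$ be a number field and $S$ a finite set of places containing the archimedean ones. Let $f\in k[t,y]$ be absolutely irreducible. If $t$ has at least three distinct poles on the smooth projective model of $f=0$, then $f=0$ has only finitely many solutions in $\mathcal O_S\times k$.
\end{theorem}

In this paper the base and the exponents vary together. The powers $\xi^{m_j}$ then lie in no finitely generated group, and the curves have unbounded genus. The earlier results of this kind that we know concern special equations. For example, Bennett and Bugeaud \cite{BB} solved $x^a+x^b+1=y^q$ for $q$ prime to $\varphi(x)$. For equations without the free variable $y$, height bounds that are uniform in the exponents were proved by Amoroso, Masser and Zannier \cite{AMZ}. We show that Theorem~\ref{Siegel} has the same uniformity as Theorem~\ref{FMZthm}: the degree in $t$ plays no role.

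\subsection{Main Theorems}
Throughout, $k$ and $S$ are as in Theorem~\ref{Siegel}. We write $h$ for the absolute logarithmic height, and $m_S(\xi)$ for the contribution of the places in $S$ to $h(\xi)$.

\begin{definition}
Let $\mathcal F_k(\ell,d)$ be the set of $f\in k[t,y]$ that have at most $\ell$ nonzero terms, have degree $d$ in $y$, and are irreducible over $k(t)$. The \emph{local degrees} $d_1,\dots,d_r$ of such an $f$ are the degrees of its irreducible factors in $k((1/t))[y]$.
\end{definition}

Thus $r$ is the number of places of the function field of $f=0$ above $t=\infty$. Our basic result is a form of Roth's theorem.

\begin{theorem}\label{mainRoth}
Let $\eps>0$. There is a constant $C=C(k,S,\ell,d,\eps)$ with the following property. Let $f\in\mathcal F_k(\ell,d)$ have local degrees $d_1,\dots,d_r$ with $r\ge3$, and put $b=\min d_Q/\max d_Q$. Then every solution $(\xi,\eta)\in k^2$ of $f=0$ satisfies
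\begin{equation}\label{rothineq}
m_S(\xi)\le\Big(\frac{2}{2+(r-2)b}+\eps\Big)h(\xi)+C\big(1+h(f)\big).
\end{equation}
\end{theorem}

When the local degrees are equal, the coefficient is $2/r+\eps$. By Dirichlet's theorem, $2/r$ is best possible for $f=(y^d-2)t-1$ over the splitting field of $y^d-2$. For integral points we deduce the following.

\begin{theorem}\label{mainSiegel}
Let $f\in\mathcal F_k(\ell,d)$, and let $(\xi,\eta)\in\mathcal O_S\times k$ satisfy $f(\xi,\eta)=0$.
\begin{enumerate}
\item[(a)] If $f$ has at least three irreducible factors over $k((1/t))$, then
\[
h(\xi)\le C(k,S,\ell,d)\,\big(1+h(f)\big).
\]
\item[(b)] If $f$ satisfies the hypotheses of Theorem~\ref{Siegel} and $h(f)\le H$, then $\xi$ lies in a finite set depending only on $k,S,\ell,d$ and $H$.
\end{enumerate}
\end{theorem}

The method also gives a uniform version of the decomposition theorem of Sprind\v zuk and Bombieri, in the case of one place. For a single curve, see \cite{Bom} and \cite[Chapter 9]{BG}.

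\begin{theorem}\label{mainRunge}
There is a constant $C=C(\ell,d)$ with the following property. Let $f\in\mathcal F_\Q(\ell,d)$ have local degrees $d_1,\dots,d_r$. Let $\xi\in\Q$ satisfy $|\xi|_v>1$ at exactly one place $v$, and suppose that $h(\xi)\ge C(1+h(f))$. Then $f(\xi,y)$ has degree $d$, and the degree of each of its irreducible factors over $\Q$ is divisible by $d/\gcd(d_1,\dots,d_r)$.
\end{theorem}

For $\xi\in\Z$ and $r\ge2$ this shows that $f(\xi,y)$ has no rational root, which is Runge's theorem. For $\xi=p^{-n}$ with $p$ prime, it is Sprind\v zuk's theorem on prime powers. In both cases the threshold is independent of $\deg_tf$.

\begin{remark}
The results have three limitations.
\begin{enumerate}
\item Our proofs do not compute the constants.
\item Pell's equation shows that two poles are not enough in Theorem~\ref{mainSiegel}. Siegel's theorem also covers curves of positive genus with one or two poles, and for these we have no uniform result.
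\item We bound the base in \eqref{expeq}. We say nothing about the finitely many bases that remain, nor about the Lang--Vojta conjecture for covers of tori in general.
\end{enumerate}
\end{remark}

\subsection{Applications}
We begin with perfect powers having few digits. The number of digits is arbitrary, and no condition is placed on the gaps between them.

\begin{theorem}\label{digits}
Let $p$ be a prime and let $\ell,a\ge1$ be integers. There is a constant $C=C(p,\ell,a)$ with the following property. Let $g\in\Z[t]$ have at most $\ell$ terms, with coefficients of absolute value at most $H$, and let $q\ge(2H)^C$ be an integer. Assume one of the following:
\begin{enumerate}
\item[(i)] $p$ is odd, $p\mid\deg g$, and $g$ has leading coefficient $a$;
\item[(ii)] $p\mid\deg g$, and $g$ is monic;
\item[(iii)] $q$ is a prime power, and $g(0)=1$.
\end{enumerate}
If $g(q)$ is a $p$-th power, then $g$ is a $p$-th power in $\Z[t]$.
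\end{theorem}

For example, there is an absolute bound for the integers $x\ge2$ for which
\[
y^3=2x^{3a}+x^b+x^c+1,\qquad 3a>b>c>0,
\]
has a solution. Likewise, the equation $y^p=1+q^{m_1}+\dots+q^{m_n}$, with $0<m_1<\dots<m_n$, has no solution once the prime $q$ is large in terms of $n$ and $p$.

Next we consider one-parameter families of unit equations, as in \cite{WX}. Here the units are replaced by powers of a variable integer, and the parameter need not be integral.

\begin{theorem}\label{unit}
Fix $f_0,\dots,f_n\in k[y]$ such that $f_1$ is nonzero and has at least three distinct roots. There is a finite set that contains $\xi$ whenever
\[
f_1(\eta)\xi^{m_1}+\dots+f_n(\eta)\xi^{m_n}=f_0(\eta),\qquad(\xi,\eta)\in\mathcal O_S\times k,
\]
for some $m_1>\dots>m_n>0$ such that $\sum_{j\ge1}f_j(y)t^{m_j}-f_0(y)$ is absolutely irreducible.
\end{theorem}

Finally, we obtain a form of Hilbert's irreducibility theorem with one finite exceptional set for all degrees in $t$.

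\begin{theorem}\label{hilbert}
Let $f\in\mathcal F_\Q(\ell,d)$ have height at most $H$ and Galois group $S_d$ over $\Qb(t)$. Assume that $t$ has at least three distinct poles on $f=0$. Then $f(\xi,y)$ is irreducible over $\Q$ for every integer $\xi$ with $|\xi|\ge C(\ell,d,H)$.
\end{theorem}

We now outline the proof. As in \cite{Zan,FMZ}, we sort the exponents by order of magnitude. We use an ultrapower to do so, a viewpoint proposed in \cite{FMZ} following Fornasiero. The main difficulty is that differentiating $y$ with respect to $t$ creates denominators whose height is of the largest order, and an auxiliary function cannot absorb this cost. In Section~\ref{scales} we therefore replace the curve by a \emph{product} of covers of tori, one for each order of magnitude. The lower orders enter each factor only through numerical coefficients of negligible height. Section~\ref{aux} uses Faltings' product theorem to prove a Liouville inequality on such products. In Section~\ref{proofs} we combine it with the filtration argument of Corvaja and Zannier \cite{CZ02}, and with the law of large numbers as used by Faltings and W\"ustholz \cite{FW}. The applications are proved in Section~\ref{apps}.

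\section{Preliminary}

\subsection{Heights}
For a place $w$ of a number field $\LL$, let $|\cdot|_w$ extend a standard absolute value of $\Q$, and put $n_w=[\LL_w:\Q_w]/[\LL:\Q]$. Then
\[
h(x)=\sum_wn_w\log^+|x|_w,\qquad m_S(\xi)=\sum_{v\in S}n_v\log^+|\xi|_v .
\]
For a nonzero vector or polynomial $F$, let $\|F\|_w$ be the largest absolute value of a coefficient, and let $h(F)=\sum_wn_w\log\|F\|_w$. Recall that
\begin{equation}\label{fund}
\big|\log|x|_w\big|\le[\Q(x):\Q]\,h(x)\qquad(x\ne0).
\end{equation}
The first lemma is the familiar gap principle; compare \cite{Len}.

\begin{lemma}\label{gap}
Let $c_1,\dots,c_N,\tau\in\Qb^*$, and let $e_1<\dots<e_N$ be integers with $\sum c_j\tau^{e_j}=0$. Then $(e_2-e_1)h(\tau)\le h(c_1,\dots,c_N)+\log N$.
\end{lemma}

\begin{proof}
At every place we have $|c_1|_w\le N_w\|c\|_w\min(1,|\tau|_w)^{e_2-e_1}$, where $N_w=N$ if $w$ is archimedean and $N_w=1$ otherwise. Apply the product formula to $c_1$.
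\end{proof}

The second is a form of Eisenstein's theorem.

\begin{lemma}\label{implicit}
Let $G\in\LL[X_1,\dots,X_n,Z]$, and let $z_0\in\LL$ be a simple root of $G(0,Z)$. Let $z(X)$ be the power series with $z(0)=z_0$ and $G(X,z(X))=0$. There are radii $\rho_w\in(0,1]$, almost all equal to $1$, with
\[
\sum_wn_w\log(1/\rho_w)\le C(n,\deg G)\,(1+h(G)),
\]
such that on the polydisc $\max_j|X_j|_w<\rho_w$ the series converges and $|z(X)-z_0|_w\le1$.
\end{lemma}

\begin{proof}
Put $Y=Z-z_0$ and divide by $G_Z(0,z_0)$. The equation becomes $Y=P(X,Y)$, where $P$ contains neither of the monomials $1$ and $Y$. Moreover $\sum n_w\log^+\|P\|_w\le C(1+h(G))$. Let $B_w=c_w\max(1,\|P\|_w)$, where $c_w=1$ at finite places and $c_w$ is a large constant at archimedean places. If $\max|X_j|_w\le\rho<B_w^{-2}$, then $Y\mapsto P(X,Y)$ is a contraction of the disc $|Y|_w\le B_w\rho$. Hence we may take $\rho_w=B_w^{-2}$.
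\end{proof}

\subsection{Siegel's Lemma and the Product Theorem}
We use two results from the literature. The first follows from the theorem of Bombieri and Vaaler \cite[\S2.9]{BG}.

\begin{lemma}\label{SL}
Consider a system of homogeneous linear equations over $\LL$ in $N$ unknowns, each of height at most $B$. If the solution space has dimension at least $\kappa N>0$, then there is a nonzero solution in $\LL^N$ of height at most $\kappa^{-1}(B+\log N)+C(\LL)$.
\end{lemma}

The second is Faltings' product theorem \cite[Theorems 3.1 and 3.3]{Fal}, in the form given by the Corollary in \cite[\S1]{Eve}.

\begin{theorem}\label{product}
Let $p\ge2$, $n_1,\dots,n_p\ge1$ and $\eps>0$. There is a constant $C$ with the following property. Let $D_1,\dots,D_p$ be positive integers with $D_j/D_{j+1}\ge C$. Let $\Psi\ne0$ be a polynomial over $\Qb$ in $p$ blocks of variables, where the block $U_j$ has $n_j$ variables and $\deg_{U_j}\Psi\le D_j$. Suppose that all derivatives $\partial^J\Psi$ with $\sum_j|J_j|/D_j\le\eps$ vanish at an algebraic point $(u_1,\dots,u_p)$. Then for some $j$ there is a nonzero $\Theta\in\Qb[U_j]$ with
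\[
\Theta(u_j)=0,\qquad\deg\Theta\le C,\qquad D_jh(\Theta)\le C\big(D_1+\dots+D_p+h(\Psi)\big).
\]
\end{theorem}

The references give a proper subvariety through $u_j$ with such bounds on its degree and height, and $\Theta$ is obtained from its Chow form. The statement also holds for $p=n_1=1$, with $\Theta=U_1-u_1$, by the multiplicativity of the Mahler measure.

\section{Separation of Scales}\label{scales}

In this section and the next we fix sequences $f_i\in\mathcal F_k(\ell,d)$, $\xi_i\in k$ and $\eta_i\in\Qb$ such that
\begin{equation}\label{seq}
f_i(\xi_i,\eta_i)=0,\qquad h(\xi_i)/(1+h(f_i))\longrightarrow\infty .
\end{equation}
We normalize one coefficient of each $f_i$ to be $1$. Fix a non-principal ultrafilter on the indices. Limits in $i$, the symbols $o$ and $O$ applied to sequences, and the words ``almost all $i$'' refer to it. We write ${}^*F$ for the ultrapower of $F$, and $f,\xi,\eta$ for the classes of our sequences. The local degrees $d_1,\dots,d_r$ of $f_i$ are the same for almost all $i$.

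\subsection{The degree valuation}
Let $F$ be a field of characteristic zero. The field ${}^*(F((1/t)))$ is henselian for the \emph{degree valuation} $-\deg_t$. Its residue field is ${}^*F$ and its value group is ${}^*\Z$.

\begin{lemma}\label{hensel}
Let $F_0$ be a subfield of ${}^*F$ that is algebraically closed in ${}^*F$. Let $\Lambda\subset{}^*\Z$ be a subgroup with torsion-free quotient. Then the algebraic closure of $F_0(t^\Lambda)$ in ${}^*(F((1/t)))$ is its henselization.
\end{lemma}

\begin{proof}
This relative algebraic closure is henselian, so it contains the henselization. By the hypotheses, its residue field is $F_0$ and its value group is $\Lambda$. A henselian field of residue characteristic zero has no proper immediate algebraic extension.
\end{proof}

Let
\[
K_0=\{x\in{}^*k:\ h(x_i)=o(h(\xi_i))\}.
\]
This field is algebraically closed in ${}^*k$ and contains the coefficients of $f$. By Lemma~\ref{gap}, the powers $\xi^\lambda$, $\lambda\in{}^*\Z$, are linearly independent over $K_0$. We may therefore identify $t^\lambda$ with $\xi^\lambda$.

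Apply Lemma~\ref{hensel} to $K_0$ and the whole group ${}^*\Z$. Henselization commutes with directed unions. So there is a finitely generated group $\Lambda\subset{}^*\Z$, containing $1$ and the exponents of $t$ in $f$, such that the irreducible factors of $f$ over the henselization of
\[
K=K_0(\xi^\Lambda)
\]
have degrees $d_1,\dots,d_r$. Over $K$ itself $f$ is irreducible, since it is irreducible over ${}^*(k(t))$. Hence $[K(\eta):K]=d$, and the degree valuation has exactly $r$ extensions to $K(\eta)$. We number them by $Q=1,\dots,r$, so that the $Q$-th has local degree $d_Q$.

Let $0=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_s=\Lambda$ be the convex subgroups of the ordered group $\Lambda$. Then $\Lambda_1=\Z$. Choose a tuple $\ba_j$ of positive elements lifting a basis of $\Lambda_j/\Lambda_{j-1}$, with $\ba_1=(1)$, and let $M_j$ be its first entry. Then $M_j/M_{j+1}\to0$, and
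\begin{equation}\label{arch}
\lim\ \langle\mu,\ba_j\rangle/M_j\in\mathbb R\setminus\{0\}\quad\text{for every integer vector }\mu\ne0 .
\end{equation}
We call $\mu$ \emph{negative} if this limit is negative. Put $K_j=K_0(\xi^{\Lambda_j})$. This is a purely transcendental extension of $K_{j-1}$. Taking degrees modulo $\Lambda_{j-1}$ defines a valuation of rank one on $K_j$ that is trivial on $K_{j-1}$. We call it the \emph{valuation of level $j$}.

\subsection{A tower of covers}

\begin{proposition}\label{tower}
There exist an integer $e\ge1$, a root $\tau=\xi^{1/e}$, fields $N_0\subset\dots\subset N_s\subset{}^*\Qb$ and elements $z_j\in N_j$ with the following properties. Here $u_j$ denotes the tuple $\tau^{\ba_j}$.
\begin{enumerate}
\item[(i)] $N_0/K_0$ is finite, $N_j=N_{j-1}(u_j,z_j)$, and $N_s$ is a finite Galois extension of $K$ containing $\eta$.
\item[(ii)] We have $G_j(u_j,z_j)=0$ for an absolutely irreducible Laurent polynomial
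\begin{equation}\label{Gj}
G_j(U_j,Z)=\prod_{\nu=1}^{\Delta_j}(Z-\nu)+\sum_{\mu\in E_j}g_{j\mu}(Z)\,U_j^\mu .
\end{equation}
Here $E_j$ is a finite set of negative vectors, and $g_{j\mu}\in N_{j-1}[Z]$ has degree less than $\Delta_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct finite Galois extensions $F_j/K_j$ by descending induction. Let $F_s$ be the Galois closure of $K(\eta)$. Suppose $F_j$ is given, with $j\ge1$, and let $K_j^h$ be the henselization at level $j$. Adjoining to $K_j^h$ the algebraic closure of $K_{j-1}$ and all roots of the entries of $\xi^{\ba_j}$ gives an algebraically closed field. Indeed, this field is henselian of residue characteristic zero, its residue field is algebraically closed, and its value group is divisible. So there are a finite Galois extension $F_{j-1}/K_{j-1}$ and an integer $e_j$ such that $F_j$ embeds over $K_j$ into $K_j^hF_{j-1}(\xi^{\ba_j/e_j})$.

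Put $e=\prod e_j$. Let $N_0$ be obtained from $F_0$ by adjoining the $e$-th roots of unity, and let $N_j=F_jN_{j-1}(u_j)$. Then $N_j/K_j$ is finite Galois. By construction, the valuation of level $j$ on $N_{j-1}(u_j)$ splits completely in $N_j$. Let $\Delta_j=[N_j:N_{j-1}(u_j)]$.

By weak approximation, some $z_j\in N_j$ has residues $1,\dots,\Delta_j$ at the $\Delta_j$ extensions of this valuation. It is then a primitive element. Its minimal polynomial has integral coefficients and reduces to $\prod(Z-\nu)$. Each coefficient is a quotient of two elements of $N_{j-1}[u_j^\mu:\mu\text{ negative}]$, with a denominator of constant term $1$. After multiplying $z_j$ by a common denominator, the minimal polynomial has the form \eqref{Gj}.

The monic irreducible factors of $G_j$ over $\overline{N_{j-1}}(U_j)$ are conjugate over $N_{j-1}$. Exactly one of them has a reduction vanishing at $Z=1$, and this factor is fixed by conjugation. Hence it is the only factor.
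\end{proof}

Put $\Omega=\prod_{j=1}^s\{1,\dots,\Delta_j\}$. The degree valuation of $K$ extends uniquely to $N_0(u_1,\dots,u_s)$. Now adjoin $z_1,\dots,z_s$ in turn. For any extension of the valuation, the values of $N_{j-1}^*$ lie in $\Q\Lambda_{j-1}$, so the irreducible polynomial $G_j(u_j,Z)$ reduces to $\prod(Z-\nu)$. By Hensel's lemma, taking the residue of $(z_1,\dots,z_s)$ is therefore a bijection from the set of extensions to $N_s$ onto $\Omega$.

Restriction to $K(\eta)$ now defines a partition $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_r$. The group $\operatorname{Gal}(N_s/K)$ acts transitively on the extensions. A fixed extension induces the $Q$-th valuation through exactly $d_Q$ of the $d$ embeddings $K(\eta)\to N_s$. Hence
\begin{equation}\label{pQ}
p_Q:=|\Omega_Q|/|\Omega|=d_Q/d .
\end{equation}

\subsection{Labels of places}
Choose representative sequences for the objects above. For almost all $i$ we obtain integer tuples $\ba_j$, algebraic numbers $\tau,u_j,z_j$, and absolutely irreducible $G_j$ over $\Qb$, such that $z_j$ is a simple root of $G_j(u_j,Z)$. We usually omit $i$ from the notation. Put
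\[
h_j=M_jh(\tau).
\]
Every element of $N_s$ is represented by numbers of bounded degree, and every element of $N_{j-1}$ has height $o(h_j)$. Thus
\begin{equation}\label{small}
1+h(G_j)=o(h_j),\qquad h_j=o(h_{j+1}).
\end{equation}
By \eqref{arch} there is $c_0>0$ such that, for almost all $i$,
\begin{equation}\label{drop}
\langle\mu,\ba_j\rangle\le-c_0M_j\qquad(\mu\in E_j).
\end{equation}

Replace each $U_j^\mu$ in \eqref{Gj} by a new variable $T_\mu$. Let $\zeta_{j\nu}(T)$ be the power series root with constant term $\nu$. Apply Lemma~\ref{implicit} over the field generated by the coefficients of $G_j$, which has bounded degree. By \eqref{small} we get numbers $\omega_i\to0$ such that, for every absolute value $w$ of $\Qb$ normalized as above,
\begin{equation}\label{conv}
\zeta_{j\nu}\text{ converges and }|\zeta_{j\nu}-\nu|_w\le1\quad\text{when all }|T_\mu|_w<\exp(-\omega_ih_j).
\end{equation}

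Fix $\theta>0$. We call $w$ \emph{$\theta$-large} for $i$ if $\log|\xi_i|_w\ge\theta h(\xi_i)$. In that case $\log|u_j^\mu|_w\le-c_0\theta h_j$ for $\mu\in E_j$. By \eqref{conv} and the Schwarz lemma, for almost all $i$ the value of $\zeta_{j\nu}$ at $T_\mu=u_j^\mu$ is within $\exp(-c_0\theta h_j/2)$ of $\nu$. These $\Delta_j$ values are therefore distinct, so they are all the roots of $G_j(u_j,Z)$. Let $\sigma_j(w)$ be the index $\nu$ that gives $z_j$. We call $\sigma(w)=(\sigma_j(w))_j\in\Omega$ the \emph{label} of $w$.

\begin{lemma}\label{label}
For almost all $i$, any two $\theta$-large absolute values that agree on $k(\eta_i)$ have labels in the same part $\Omega_Q$.
\end{lemma}

\begin{proof}
For a sequence $(w_i)$ of $\theta$-large absolute values, the set
\[
\{x\in N_s:\ \log^+|x_i|_{w_i}=o(h(\xi_i))\}
\]
is a valuation ring. It contains $K_0$ by \eqref{fund}, and its maximal ideal contains $\xi^\lambda$ for every negative $\lambda\in\Lambda$. So it extends the degree valuation. The residue of $(z_1,\dots,z_s)$ is $\lim\sigma(w_i)$. Two sequences that agree on the fields $k(\eta_i)$ induce the same valuation on $K(\eta)$, so their limiting labels lie in the same part. If the lemma failed, a choice of counterexamples for almost all $i$ would contradict this.
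\end{proof}

\section{Auxiliary Functions}\label{aux}

\subsection{The linear systems}
For almost all $i$ the ring
\[
\mathcal A_i=\Qb[U_1^{\pm1},\dots,U_s^{\pm1},Z_1,\dots,Z_s]\big/\big(G_1(U_1,Z_1),\dots,G_s(U_s,Z_s)\big)
\]
is a domain, because it is the coordinate ring of a product of irreducible varieties. It has the basis $U^\lambda Z^\alpha$, where $\lambda=(\lambda_1,\dots,\lambda_s)$ is an integer vector and $0\le\alpha_j<\Delta_j$. Define $\deg U^\lambda=\sum_j\langle\lambda_j,\ba_j\rangle\in\Z$, so that $u^\lambda=\tau^{\deg U^\lambda}$.

For $\sigma\in\Omega$ and $\varphi\in\mathcal A_i$, let $\varphi^\sigma$ be the formal series in $U$ obtained by substituting $Z_j=\zeta_{j\sigma_j}((U_j^\mu)_\mu)$. It has only finitely many terms above any given degree. Let $\deg_Q\varphi$ be the largest degree of a monomial occurring in some $\varphi^\sigma$ with $\sigma\in\Omega_Q$.

Let $L\ge1$, and let $R$ be a parameter that tends to infinity \emph{after} $i$ has been fixed. Put $D=\lfloor R/h_1\rfloor$. Let $V_i\subset\mathcal A_i$ be spanned by the $U^\lambda Z^\alpha$ with
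\[
0\le\deg U^\lambda<D,\qquad\|\lambda_j\|_\infty\le LR/h_j\quad(2\le j\le s).
\]
Since $\ba_1=(1)$, the integer $\lambda_1$ is determined by $\lambda_2,\dots,\lambda_s$ and the degree, and $|\lambda_1|=O(LR/h_1)$. In particular
\[
\dim V_i=WD,\qquad W:=|\Omega|\cdot\#\{(\lambda_2,\dots,\lambda_s):\|\lambda_j\|_\infty\le LR/h_j\}.
\]

\begin{lemma}\label{count}
For every $\delta>0$ there is $L$ such that the following holds for almost all $i$ and all large $R$. For each $Q$ and each integer $n\ge-dD$, the space $\{\varphi\in V_i:\deg_Q\varphi<n\}$ has codimension at most $(1+\delta)p_QW$ in $\{\varphi\in V_i:\deg_Q\varphi\le n\}$.
\end{lemma}

\begin{proof}
A monomial $U^\lambda$ of degree $n$ in $\varphi^\sigma$ is obtained from a monomial of $V_i$ by multiplying, for each $j$, by some number $k_j$ of factors $U_j^\mu$ with $\mu\in E_j$. By \eqref{drop},
\[
k_j\le\frac{(d+1)D}{c_0M_j}\le\frac{(d+1)R}{c_0h_j}.
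\]
Hence $\|\lambda_j\|_\infty\le(L+c)R/h_j$ for $j\ge2$, where $c$ is independent of $L$. For large $L$, at most $(1+\delta)W/|\Omega|$ monomials of degree $n$ satisfy these bounds. Each gives one linear condition for each $\sigma\in\Omega_Q$.
\end{proof}

\subsection{A Liouville inequality}
Given indices $i_1,\dots,i_m$, put $\mathcal A=\bigotimes_l\mathcal A_{i_l}$ and $V=\bigotimes_lV_{i_l}$, with the same $R$ in each factor. There are now $ms$ blocks of variables $U_\bb$, indexed by the pairs $\bb=(l,j)$ in lexicographic order. We write $h_\bb,G_\bb,u_\bb,z_\bb$ for the corresponding data. Let $\LL\supset k$ be a number field containing $\tau$, $\eta$, the $z_j$ and the coefficients of the $G_j$ for these $m$ indices. A place of $\LL$ that is $\theta$-large for all of them has a label $\sigma(w)\in\Omega^m$.

\begin{proposition}\label{liouville}
Fix $m,L\ge1$ and $\theta,\kappa,\beta_0,\eps>0$. There exist a set $I$ in the ultrafilter and a constant $\Gamma$ with the following property. Let $i_1,\dots,i_m\in I$ satisfy $h_{(l+1,1)}\ge\Gamma h_{(l,s)}$ for $l<m$. Let $\cW$ be a set of places of $\LL$ that are $\theta$-large for all the $i_l$, and let $|\beta_w|\le\beta_0$ for $w\in\cW$. Suppose that, for all large $R$, the elements $\Phi\in V$ satisfying
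\begin{equation}\label{cond}
\log|u^\lambda|_w\le\beta_wR\quad\text{for all }w\in\cW\text{ and all }U^\lambda\text{ occurring in }\Phi^{\sigma(w)}
\end{equation}
form a space of dimension at least $\kappa\dim V$. Then
\begin{equation}\label{concl}
\sum_{w\in\cW}n_w\beta_w+\sum_{w\notin\cW}n_w\sum_{l=1}^m\frac{\log^+|\xi_{i_l}|_w}{h(\xi_{i_l})}\ge-\eps .
\end{equation}
\end{proposition}

\begin{proof}
We use two small parameters, choosing $\eps'$ first and $\omega$ afterwards. By \eqref{small} we may require that, on $I$,
\[
1+h(G_j)\le\omega h_j,\qquad h_j\le\omega h_{j+1},\qquad\omega_i\le\omega .
\]
We take $\Gamma=1/\omega$. The letter $c$ denotes constants independent of $\eps'$, $\omega$, the indices $i_l$ and $R$. Error terms $O(\log R)$ may depend on the indices; they are absorbed into $\omega R$ by taking $R$ large.

Expanding a basis element of $V$ at $\sigma(w)$ gives a sum of \emph{terms}. Each term is a monomial of $V$, multiplied for every $\bb$ by a term of some order $k_\bb$ from a power of one of the series $\zeta$. Put $Y=\sum k_\bb h_\bb$. By \eqref{fund} and \eqref{drop}, the monomial $U^\lambda$ of such a term satisfies
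\begin{equation}\label{term}
\log|u^\lambda|_w\le cR-c_0\theta Y\qquad(w\in\cW).
\end{equation}

\smallskip
\noindent{\bf Step 1: a small solution.}
Condition \eqref{cond} is a linear system in the coefficients of $\Phi$. By \eqref{term}, only terms with $Y\le cR$ enter it. Bound their coefficients at every place by Lemma~\ref{implicit} and Cauchy's inequalities. Since $k_\bb\le cR/h_\bb$, each equation has height at most
\[
c\sum_\bb\frac{R}{h_\bb}\big(1+h(G_\bb)\big)+O(\log R)\le c\omega R .
\]
Lemma~\ref{SL} gives a nonzero $\Phi$ over $\LL$ that satisfies \eqref{cond} and has $h(\Phi)\le c\omega R$.

\smallskip
\noindent{\bf Step 2: nonvanishing.}
Substitute $U_\bb=u_\bb(1+X_\bb)$, coordinate by coordinate. Let $z_\bb(X_\bb)$ be the power series root of $G_\bb$ with constant term $z_\bb$. Then $\Phi$ becomes a power series $\Phi(X)=\sum\gamma_JX^J$ over $\LL$. We claim that
\begin{equation}\label{index}
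\gamma_J\ne0\quad\text{for some $J$ with}\quad\sum_\bb|J_\bb|h_\bb\le c\eps'R .
\end{equation}

Let $\Psi$ be the norm of $\Phi$ from $\mathcal A$ to the ring of Laurent polynomials in the $U_\bb$. It is nonzero because $\mathcal A$ is a domain, and it is divisible by $\Phi$ in $\mathcal A$. It is a determinant of size $|\Omega|^m$, so
\[
h(\Psi)\le|\Omega|^mh(\Phi)+O(\log R)\le c\omega R .
\]
After multiplication by a monomial, $\Psi$ is a polynomial of degree at most $D_\bb=\lceil cR/h_\bb\rceil$ in $U_\bb$. Note that $\sum D_\bb\le c\omega R$.

Let $C$ be the constant of Theorem~\ref{product} for $\eps'$. For small $\omega$, the ratios of consecutive $D_\bb$ exceed $C$. If \eqref{index} fails, then the theorem applies to $\Psi$ at the point $(u_\bb)$. It gives a block $\bb$ and a polynomial $\Theta\ne0$ with
\[
\Theta(u_\bb)=0,\qquad\deg\Theta\le C,\qquad h(\Theta)\le cC\omega h_\bb .
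\]
By \eqref{arch}, after shrinking $I$ there is $c(C)>0$ such that $|\langle\mu,\ba_j\rangle|\ge c(C)M_j$ for all nonzero $\mu$ with $\|\mu\|_\infty\le C$. Lemma~\ref{gap} then gives $c(C)h_\bb\le h(\Theta)+c\log(C+1)$. Since $h_\bb\ge1/\omega$, this is impossible for small $\omega$. This proves \eqref{index}.

\smallskip
\noindent{\bf Step 3: local estimates.}
Once its denominators are cleared, $G_\bb(u_\bb(1+X_\bb),Z)$ has bounded degree and height at most $ch_\bb$. Let $\rho_{\bb,w}$ be the radii given by Lemma~\ref{implicit}, halved at the archimedean places. Then $\sum_wn_w\log(1/\rho_{\bb,w})\le ch_\bb$. Let $B_w$ be the supremum of $|\Phi(X)|_w$ on the product of the corresponding polydiscs. Cauchy's inequality and the product formula, applied to the coefficient in \eqref{index}, give
\begin{equation}\label{prodform}
0\le\sum_wn_w\log B_w+c\eps'R .
\end{equation}
On these polydiscs $|(1+X)^\lambda|_w$ equals $1$ at finite places, and is at most $2^{\|\lambda\|_1}$ at archimedean places.

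Let $w\notin\cW$. In the $l$-th factor, the monomials of $V$ have degree between $0$ and $R/h(\tau_{i_l})$. They also satisfy $\|\lambda\|_1\le c\omega R$. Therefore
\begin{equation}\label{away}
\log B_w\le\log\|\Phi\|_w+R\sum_l\frac{\log^+|\xi_{i_l}|_w}{h(\xi_{i_l})}+\mathcal E_w,\qquad\sum_{w\notin\cW}n_w\mathcal E_w\le c\omega R .
\end{equation}
Here $\mathcal E_w$ accounts for the factors $(1+X)^\lambda$, the number of monomials, and the powers $z_\bb(X_\bb)^{\alpha_\bb}$. The last contribution does not depend on $R$.

Let $w\in\cW$. By \eqref{conv}, the series $\zeta$ selected by $\sigma(w)$ converge absolutely at $U=u(1+X)$. They are roots of the $G_\bb$, and by the definition of the label they take the values $z_\bb$ at $X=0$. So they equal $z_\bb(X_\bb)$, and $\Phi(X)=\Phi^{\sigma(w)}(u(1+X))$.

By \eqref{cond}, the terms with $\log|u^\lambda|_w>\beta_wR$ cancel, and we discard them. By \eqref{conv} and \eqref{term}, each remaining term has absolute value at most
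\[
\|\Phi\|_w\exp\big(c\omega R+c\omega Y+\min\{\beta_wR,\ cR-c_0\theta Y\}\big).
\]
Use the first entry of the minimum for $Y\le c'R$, and the second for $Y>c'R$, where $c'$ is a large constant. The number of terms up to a given $Y$ is polynomial in $R$ and $Y$. For small $\omega$ we obtain
\begin{equation}\label{near}
\log B_w\le\log\|\Phi\|_w+\beta_wR+c\omega R .
\end{equation}

Finally, $\sum_{w\in\cW}n_w\le1/\theta$. Substituting \eqref{away} and \eqref{near} into \eqref{prodform}, we find that the left side of \eqref{concl} is at least $-c(\eps'+\omega)$. This exceeds $-\eps$ when $\eps'$ and $\omega$ are small.
\end{proof}

\section{Proofs of the Main Theorems}\label{proofs}

\begin{proof}[Proof of Theorem \ref{mainRoth}]
Suppose the theorem is false. Taking $C=i$ gives sequences satisfying \eqref{seq}, with $\eta_i\in k$, for which \eqref{rothineq} fails. Put
\[
g=\Big(\frac r2-1\Big)b,\qquad\theta_v=\lim\frac{\log^+|\xi_i|_v}{h(\xi_i)},\qquad\vartheta=\sum_{v\in S}n_v\theta_v .
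\]
Then $\vartheta\ge1/(1+g)+\eps$. We will show that $\vartheta\le1/(1+g)$.

Let $S_+=\{v\in S:\theta_v>0\}$, and fix $\theta$ with $0<\theta<\min_{S_+}\theta_v$. Let $v\in S_+$. Since $\eta_i\in k$, Lemma~\ref{label} shows that, for almost all $i$, the labels of all absolute values above $v$ lie in a single part $\Omega_{Q(v)}$.

Fix $0<\delta\le1/(2d)$ and choose $L$ by Lemma~\ref{count}. Put $p=\min p_Q$ and $b_Q=p/p_Q$. By \eqref{pQ} we have $p\ge1/d$ and $b\le b_Q\le1$. Define
\[
V_i'=\{\varphi\in V_i:\ \deg_Q\varphi\le b_QD\text{ for all }Q\}.
\]
By Lemma~\ref{count},
\begin{equation}\label{dimV}
\dim V_i'\ge WD\Big(1-(1+\delta)\sum_Qp_Q(1-b_Q)\Big)\ge(rp-\delta)WD .
\end{equation}

Fix $Q$, and take a basis $\varphi_0,\varphi_1,\dots$ of $V_i'$ adapted to the filtration by $\deg_Q$, in order of decreasing degree. Lemma~\ref{count} gives $\deg_Q\varphi_x\le Dy_x$, where
\[
y_x=b_Q+\frac1D-\frac{x}{(1+\delta)p_QWD}\qquad(0\le x<\dim V_i').
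\]
We have $|y_x|\le d+1$. By \eqref{dimV}, for large $R$ the mean of the $y_x$ is at most
\[
b_Q-\frac{rp-\delta}{2(1+\delta)p_Q}+\delta\le\Big(1-\frac r2\Big)b_Q+2d\delta\le-g+2d\delta .
\]

Fix $m\ge2|S|(d+1)^2/\delta^2$. Consider indices $i_1,\dots,i_m$ for which the above holds, and for which $\log|\xi_{i_l}|_v/h(\xi_{i_l})$ is within $\delta$ of $\theta_v$ for all $v\in S_+$. For $v\in S_+$, use in each factor the basis attached to $Q(v)$. The products $\varphi_{x_1}\otimes\dots\otimes\varphi_{x_m}$ form a basis of $V'=\bigotimes_lV'_{i_l}$. By Chebyshev's inequality, all but a proportion of at most $1/(2|S|)$ of them satisfy
\[
y_{x_1}+\dots+y_{x_m}\le m(-g+2d\delta+\delta).
\]
In the $l$-th factor, $D\log|\tau|_w/R$ tends to $\log|\xi_{i_l}|_v/h(\xi_{i_l})$ for $w\mid v$, as $R\to\infty$. So these products satisfy the inequality in \eqref{cond} at every $w\mid v$, with
\[
\beta_w=m(-g\theta_v+c\delta),
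\]
where $c$ depends only on $d$ and $k$.

Let $\cW$ be the set of places above $S_+$. Intersecting the spans of these products over $v\in S_+$, we see that the solutions of \eqref{cond} form a space of dimension at least
\[
\tfrac12\dim V'\ge\tfrac12(2d)^{-m}\dim V .
\]
Apply Proposition~\ref{liouville} with $\kappa=\frac12(2d)^{-m}$ and with $\delta$ in place of $\eps$. Sufficiently separated indices exist, because $h(\xi_i)\to\infty$ and every set in the ultrafilter is infinite. Dividing \eqref{concl} by $m$, we get
\[
-g\vartheta+(1-\vartheta)\ge-c'\delta,
\]
with $c'$ independent of $\delta$. Letting $\delta\to0$ gives $\vartheta\le1/(1+g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainSiegel}]
For $\xi\in\mathcal O_S$ we have $m_S(\xi)=h(\xi)$. Since $r\ge3$ and $b\ge1/d$, part (a) follows from Theorem~\ref{mainRoth}.

For (b), we claim that there is a number field $k'\supset k$, depending only on $k,\ell,d,H$, such that the monic irreducible factors of $f$ over $\Qb((1/t))$ are defined over $k'((1/t))$. These factors correspond to the poles of $t$. So (b) follows from the claim, part (a) over $k'$, and Northcott's theorem.

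Suppose the claim is false. Choose number fields $k\subset k_1\subset k_2\subset\cdots$ with union $\Qb$, and polynomials $f_i$ for which $k_i$ does not suffice. Normalize one coefficient of $f_i$ to be $1$. By Northcott's theorem, the class $f$ of $(f_i)$ has its coefficients in $k$. Apply Lemma~\ref{hensel} with $F=F_0=\Qb$ and $\Lambda={}^*\Z$. The factors of $f$ are then defined over the henselization of $\Qb(t^\Lambda)$, and hence over that of $k_n(t^\Lambda)$ for some $n$. The latter is contained in ${}^*(k_n((1/t)))$. So $k_n$ suffices for almost all $f_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainRunge}]
For large $C$, Lemma~\ref{gap} shows that the leading coefficient of $f$ in $y$ does not vanish at $\xi$. If the remaining assertion is false, there are sequences satisfying \eqref{seq} with $k=\Q$, such that $d'=[\Q(\eta_i):\Q]$ is constant for almost all $i$ and some $d'p_Q$ is not an integer.

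Let $v_i$ be the place with $|\xi_i|_{v_i}>1$. Then $\log|\xi_i|_{v_i}=h(\xi_i)$, so every $w\mid v_i$ is $1$-large. Let $\cW_Q$ be the set of places $w\mid v_i$ of $\LL$ with label in $\Omega_Q$, and put $s_Q=\sum_{w\in\cW_Q}n_w$. By Lemma~\ref{label}, the set $\cW_Q$ is the preimage of a set of places of $\Q(\eta_i)$. Hence $d's_Q\in\Z$, and $s_Q$ is constant for almost all $i$. Since $\sum s_Q=\sum p_Q=1$, it suffices to prove that $s_Q\le p_Q$ for every $Q$.

Fix a small $\delta>0$ and choose $L$ by Lemma~\ref{count}. The elements $\varphi\in V_i$ with
\[
\deg_Q\varphi<D-\Big\lfloor\frac{(1-\delta)D}{(1+\delta)p_Q}\Big\rfloor
\]
form a space of dimension at least $\delta\dim V_i$. For large $R$ they satisfy \eqref{cond} with $m=1$, $\cW=\cW_Q$ and $\beta_w=1-(1-2\delta)/p_Q$. Proposition~\ref{liouville} gives
\[
s_Q\Big(1-\frac{1-2\delta}{p_Q}\Big)+1-s_Q\ge-\delta .
\]
Letting $\delta\to0$, we obtain $s_Q\le p_Q$.
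\end{proof}

\section{Applications}\label{apps}

\subsection{Perfect Powers with Few Digits}

\begin{proof}[Proof of Theorem \ref{digits}]
Assume that $g(q)$ is a $p$-th power and that $g$ is not a $p$-th power in $\Z[t]$. As $\Z[t]$ is integrally closed, $g$ is not a $p$-th power in $\Q(t)$. Nor is it one in $\Qb(t)$. Otherwise $g=cg_1^p$ with $c\in\Q$ and $g_1\in\Q[t]$; since $g(q)\ne0$, this would force $c$ to be a $p$-th power. Hence $y^p-g(t)$ is irreducible over $\Qb(t)$. It has at most $\ell+1$ terms and height at most $\log H$.

In case (i), this polynomial has $p\ge3$ roots in $k((1/t))$, where $k$ is the splitting field of $y^p-a$. Theorem~\ref{mainSiegel}(a) gives $\log q\le C'(1+\log H)$.

In case (ii) it has a root in $\Q((1/t))$. By Theorem~\ref{mainRunge}, $y^p-g(q)$ is irreducible unless $\log q\le C'(1+\log H)$.

In case (iii) the polynomial $t^{\deg g}(y^p-g(1/t))$ has a root in $\Q((1/t))$, and we apply Theorem~\ref{mainRunge} to it with $\xi=1/q$.

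In each case we contradict $q\ge(2H)^C$ for large $C$.
\end{proof}

\subsection{Families of Unit Equations}

\begin{proof}[Proof of Theorem \ref{unit}]
Enlarge $k$ so that it contains the roots of $f_1$. Put $f=\sum_{j\ge1}f_j(y)t^{m_j}-f_0(y)$. Its height, its number of terms and its degree in $y$ do not depend on the exponents. The polynomial $t^{-m_1}f$ reduces to $f_1(y)$ modulo $1/t$. By Hensel's lemma, $f$ has at least three irreducible factors over $k((1/t))$. Now apply Theorem~\ref{mainSiegel}(a) and Northcott's theorem.
\end{proof}

\subsection{Hilbert Irreducibility}

\begin{proof}[Proof of Theorem \ref{hilbert}]
Let $a_0(t)$ be the leading coefficient of $f$ in $y$. It does not vanish at large $\xi$, by Lemma~\ref{gap}. Replacing $f$ by $a_0^{d-1}f(t,y/a_0)$, and enlarging $\ell$ and $H$, we may assume that $f$ is monic. Let $y_1,\dots,y_d$ be its roots.

Fix $1\le n\le d/2$. Choose an integer $c$, bounded in terms of $d$, such that the products $\prod_{j\in J}(c-y_j)$ with $|J|=n$ are distinct. Put
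\[
F_n(t,y)=\prod_{|J|=n}\Big(y-\prod_{j\in J}(c-y_j)\Big)\in\Q[t,y].
\]
The coefficients of $F_n$ in $y$ are universal polynomials in $c$ and the coefficients of $f$ in $y$. So its height and its number of terms are bounded in terms of $\ell,d,H$. It is absolutely irreducible, because $S_d$ is transitive on $n$-subsets.

Let $\pi\in S_d$ generate an inertia group at $t=\infty$. The poles of $t$ on $f=0$ correspond to the orbits of $\pi$ on letters, and those on $F_n=0$ correspond to its orbits on $n$-subsets. The permutation representation on letters embeds in the one on $n$-subsets. Comparing the $\pi$-invariant subspaces shows that $t$ has at least three poles on $F_n=0$.

If $f(\xi,y)$ has a factor of degree $n$ over $\Q$, then $F_n(\xi,y)$ has a rational root. By Theorem~\ref{mainSiegel}(b), $|\xi|$ is then bounded in terms of $\ell,d,H$.
\end{proof}

\end{document}
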